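\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{plain}
\newtheorem{mainresult}{Theorem}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\newcommand{\BoundaryStatement}{Let $X$ be a smooth affine variety with a
nonconstant local spray. Let $Y$ be any smooth projective completion of $X$,
and put $D=Y\setminus X$. Then, for every field $K\supset\CC$, the maps
\[
 D(K)/R\longrightarrow Y(K)/R\qquad\text{and}\qquad
 \CH_0(D_K)\longrightarrow\CH_0(Y_K)
\]
are bijective.}
\newcommand{\ComplementStatement}{Let $D=\{F=0\}\subset\PP^n$, $n\ge2$, be a
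very general hypersurface of degree $d$.
\begin{enumerate}
\item For $d\le2$ the complement $\PP^n\setminus D$ is algebraically elliptic.
For $d\ge4$, and for $(d,n)=(3,4)$, it has only constant sprays.
\item The complement is dominated by an affine space if $(d,n)=(3,4)$, or if
$n$ is large enough in terms of $d$.
\item Let $(d,n)=(3,4)$. The simply connected fourfold $\{F=1\}\subset\Aff^5$
is dominated by an affine space and has only constant sprays. The complement
in $D$ of a smooth hyperplane section also has only constant sprays.
\end{enumerate}}
\newcommand{\FamilyStatement}{There is a dense Zariski-open set
$\Omega\subset|\OO_{\PP^2\times\PP^3}(2,2)|$ of smooth divisors for which the
affine fivefolds $X_D=(\PP^2\times\PP^3)\setminus D$ behave as follows.
\begin{enumerate}
\item For every $D\in\Omega$ there is a surjective morphism $\Aff^6\to X_D$.
\item The set of $D$ such that $X_D$ is algebraically elliptic is dense in
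$\Omega$ for the Euclidean topology.
\item For very general $D$, the variety $X_D$ has only constant sprays.
\end{enumerate}}

\title[Ellipticity and rationality at infinity]{Algebraic ellipticity of affine
varieties and rationality at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
If a smooth affine variety carries a nonconstant algebraic spray, then any
smooth projective completion and its boundary have the same $R$-equivalence
classes and the same Chow group of zero-cycles over every field. It follows
that the complement of a very general hypersurface of degree $d\ne3$ in
$\PP^n$, $n\ge2$, is algebraically elliptic if and only if $d\le2$. The
complement of a very general cubic threefold is holomorphically elliptic and
dominated by an affine space, but all its algebraic sprays are constant. Thus
Gromov's question on unirational varieties has a negative answer in its affine
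form. We also show that algebraic ellipticity is neither open nor closed in a
family of complements of smooth ample divisors.
\end{abstract}
\maketitle

\section*{Introduction}
The ground field is $\CC$. An algebraic spray on a smooth variety $X$ is a
morphism to $X$ from a vector bundle over $X$ which is the identity on the zero
section. Following Gromov \cite{Gro}, one calls $X$ algebraically elliptic if
some spray is submersive at the origin of each fiber. Such a variety is an Oka
manifold, and it is the image of a morphism from $\Aff^{\dim X+1}$ \cite{Kus}.

Gromov asked whether, conversely, all smooth projective unirational varieties
are algebraically elliptic \cite[3.5.B$''$]{Gro}. The answer is positive for
retract rational varieties \cite{Ban}, smooth cubics \cite{KZcubic}, smooth
quartic double spaces \cite{DKZ}, and general divisors of bidegree $(2,2)$ in
$\PP^2\times\PP^2$ \cite{Zai}. The last three results show that a projective
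variety can be elliptic without being stably rational.

A complete variety is unirational exactly when it receives a dominant morphism
from an affine space \cite{AKZ}. In this form the question makes sense for
affine varieties too. The natural test cases are the complements
$Y\setminus D$, where $Y$ is smooth and projective of dimension at least two
and $D$ is a smooth rationally connected ample divisor. An, Du, Guo, Wang and
Xie proved that all of them are holomorphically elliptic
\cite[Theorem~5.10 and Corollary~5.11]{ADGWX}; complements of cubics were
treated earlier in \cite{Xie}. In particular, the complement of a smooth
hypersurface of degree at most $n$ in $\PP^n$, $n\ge2$, is holomorphically
elliptic.

We show that algebraic ellipticity of affine varieties is restricted by
invariants from the rationality problem. These invariants of the
\emph{boundary} give obstructions even when the variety itself is rational.

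By a \emph{local spray} we mean a morphism $s:U\times\Aff^1\to X$ with
$s(u,0)=u$, where $U\subset X$ is open and nonempty. It is \emph{constant} if it
does not depend on the second variable. We say that $X$ \emph{has only constant
sprays} if all its local sprays are constant. In positive dimension this
excludes algebraic ellipticity. For a projective scheme $W$ over a field $K$,
$R$-equivalence on $W(K)$ is generated by the relations
$\gamma(0)\sim\gamma(\infty)$ for $K$-morphisms $\gamma:\PP^1_K\to W$. In the
first theorem the boundary may be singular and reducible.

\begin{mainresult}\label{main:boundary}
\BoundaryStatement
\end{mainresult}

Combining this with recent work on the rationality problem
\cite{EGFS,Hot,BBPZ}, we decide ellipticity for the complement of a very general
hypersurface in every dimension and in every degree other than three.

\begin{mainresult}\label{main:complements}
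\ComplementStatement
\end{mainresult}

Thus every degree $d\ge3$ yields rational affine varieties which are
holomorphically elliptic and dominated by an affine space, but are not
algebraically elliptic. The last assertion of~(3) should be compared with the
ellipticity of all smooth projective cubic threefolds. Our third result shows
that the obstruction can disappear on a dense set of parameters.

\begin{mainresult}\label{main:family}
\FamilyStatement
\end{mainresult}

Here is the idea of Theorem~\ref{main:boundary}. A general orbit of a
nonconstant spray ends on $D$, and this defines a rational map
$Y\dashrightarrow D$. Each point is joined to its image by its orbit, which
gives surjectivity. For injectivity we let the starting point tend to a point
of $D$. The orbit degenerates to a tree of rational curves. By the maximum
principle, the path in this tree from the starting point to the endpoint lies
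entirely in $D$. So the endpoint map is a homotopy inverse to the inclusion of
the boundary.

Several ingredients have precedents. Specialization of $R$-equivalence is due
to Madore and Koll\'ar, see \cite{Kol}. Affine lines over nonclosed fields and
their points at infinity are studied in \cite{CZ}. The failure of surjectivity
of $\CH_0(D_K)\to\CH_0(Y_K)$ is what the degeneration method of \cite{Voi,CTP}
detects in the form given to it in \cite{Sch,LS}. For additive group actions,
the standard way of passing to the boundary is through an associated graded
ring \cite{KML}; this uses the group law, which a spray lacks. The main new
point is injectivity, and it is injectivity that applies to complements in
rational varieties. Theorem~\ref{main:family} uses the family of Hassett,
Pirutka and Tschinkel \cite{HPT}.

We do not settle Gromov's question for projective varieties. The case of cubics
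in $\PP^3$ and in $\PP^n$, $n\ge5$, also remains open; see the final remark.

\section{The boundary of an affine variety with a spray}

\begin{theorem}[Theorem~\ref{main:boundary}]\label{thm:boundary}
\BoundaryStatement
\end{theorem}

Throughout the section $X$, $Y$ and $D$ are as in the theorem, and $D$ carries
its reduced structure.

\subsection{The endpoint map}

\begin{lemma}\label{lem:endpoint}
There are a dense open set $U\subset X$, a morphism
$\bar s:U\times\PP^1\to Y$, a composition $\sigma:Y'\to Y$ of blowups with
smooth centers, and a morphism $\varepsilon:Y'\to D$ with the following
properties. The morphism $\sigma$ is an isomorphism over $U$, and
\[
 \bar s(U\times\Aff^1)\subset X,\qquad \bar s(u,0)=u,\qquad
 \bar s(u,\infty)=\varepsilon(\sigma^{-1}(u)).
\]
\end{lemma}
\begin{proof}
Take a nonconstant local spray $s:U\times\Aff^1\to X$. For some $t_0$ the map
$s(\cdot,t_0)$ differs from the inclusion. After shrinking $U$ we have
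$s(u,t_0)\ne u$ for all $u$, so every orbit is nonconstant. The indeterminacy
locus of the rational map $U\times\PP^1\dashrightarrow Y$ has codimension at
least two, hence is a proper closed subset of $U\times\{\infty\}$. Shrinking $U$
again, we obtain the morphism $\bar s$. An affine variety contains no complete
curve, so $\bar s(u,\infty)\in D$ for all $u$. Hironaka's theorem resolves the
rational map $\bar s(\cdot,\infty):Y\dashrightarrow D$ by blowups with smooth
centers. Finally, we remove from $U$ the images of these centers.
\end{proof}

For any field $K\supset\CC$, the map $Y'(K)\to Y(K)$ is onto, because the fibers
of each blowup are projective spaces. Blowing up a smooth center in a smooth
projective variety of characteristic zero changes neither the set of
$R$-equivalence classes \cite[Proposition~10]{CTS} nor the Chow group of
zero-cycles \cite[Example~16.1.11]{Ful}. Hence $\sigma$ induces bijections
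\begin{equation}\label{eq:blowup}
 \sigma_*:Y'(K)/R\longrightarrow Y(K)/R,\qquad
 \sigma_*:\CH_0(Y'_K)\longrightarrow\CH_0(Y_K).
\end{equation}

\subsection{Affine lines starting near the boundary}
Fix a field $K\supset\CC$, and let $\nu$ be the $\pi$-adic valuation of
$L=K((\pi))$. A point $y\in Y(L)=Y(K[[\pi]])$ has a reduction
$\overline y\in Y(K)$.

\begin{lemma}\label{lem:chain}
Let $\gamma:\PP^1_L\to Y_L$ be an $L$-morphism.
\begin{enumerate}
\item The points $\overline{\gamma(0)}$ and $\overline{\gamma(\infty)}$ are
$R$-equivalent on $Y_K$.
\item If $\gamma(\Aff^1_L)\subset X_L$ and $\overline{\gamma(0)}\in D(K)$, then
both points lie on $D_K$ and are $R$-equivalent on $D_K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $Y$ in $\PP^N$ and write
\[
 \gamma(t)=[g_0+g_1t+\dots+g_kt^k],\qquad g_j\in L^{N+1},\quad g_0,g_k\ne0.
\]
We may assume that $k\ge1$. For $g_j\ne0$, let $\nu_j$ be the least valuation of
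a coordinate of $g_j$, and let $\bar g_j\in K^{N+1}\setminus\{0\}$ be the
reduction of $\pi^{-\nu_j}g_j$. The two points in question are $[\bar g_0]$ and
$[\bar g_k]$.

Let $0=j_0<\dots<j_r=k$ be the abscissas of the vertices of the lower convex
hull of the points $(j,\nu_j)$. Fix $i\in\{1,\dots,r\}$. Let $-\lambda$ be the
slope of the $i$th edge, and let $J$ be the set of indices at which
$\nu_j+j\lambda$ is minimal. Its smallest element is $j_{i-1}$ and its largest
is $j_i$. Choose a positive integer $m$ with $m\lambda\in\mathbb Z$ and put
$L'=K((\pi^{1/m}))$. Give $L'(t)$ the Gauss valuation, whose value on a
polynomial is the least valuation of a coefficient. Its valuation ring $A$ has
residue field $K(t)$.

The point $P=\gamma(\pi^\lambda t)$ belongs to $Y(L'(t))=Y(A)$. Its reduction is
\[
 \gamma_i(t)=\Bigl[\sum_{j\in J}\bar g_jt^j\Bigr]\in Y(K(t)).
\]
This is a $K$-morphism $\gamma_i:\PP^1_K\to Y_K$ with
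$\gamma_i(0)=[\bar g_{j_{i-1}}]$ and $\gamma_i(\infty)=[\bar g_{j_i}]$. The chain
$\gamma_1,\dots,\gamma_r$ proves~(1).

For~(2) it is enough to show that each $\gamma_i$ maps into $D_K$. If it does
not, the reduction of $P$ lies in the open set $X$. Since $A$ is local, it
follows that $P\in X(A)$. Let $\varphi\in\OO(X)$. By hypothesis
$\varphi\circ\gamma$ is a polynomial $\sum c_jt^j\in L[t]$. Then
\[
 \varphi(P)=\sum c_j\pi^{j\lambda}t^j\in A,
\]
and in particular $c_0=\varphi(\gamma(0))$ lies in $K[[\pi]]$. This holds for
every $\varphi$. As $X$ is affine, $\gamma(0)$ extends to a $K[[\pi]]$-point of
$X$. Hence $\overline{\gamma(0)}\in X(K)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
\emph{Comparing $\sigma$ and $\varepsilon$.}
Let $y'\in Y'(K)$. The completed local ring of $Y'_K$ at $y'$ is a power series
ring over $K$, and a nonzero power series remains nonzero on a general line
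through the origin. Hence there is a $K[[\pi]]$-point of $Y'$ with reduction
$y'$ whose generic point lies in $\sigma^{-1}(U)$. Let $u\in U(L)$ be the image
of that generic point, and put $\gamma=\bar s(u,\cdot)$. By
Lemma~\ref{lem:endpoint},
\[
 \gamma(\Aff^1_L)\subset X_L,\qquad
 \overline{\gamma(0)}=\sigma(y'),\qquad
 \overline{\gamma(\infty)}=\varepsilon(y').
\]
Lemma~\ref{lem:chain} now gives, for every $K$ and every $y'\in Y'(K)$:
\begin{enumerate}
\item[(a)] $\sigma(y')$ and $\varepsilon(y')$ are $R$-equivalent on $Y_K$;
\item[(b)] if $\sigma(y')\in D(K)$, they are $R$-equivalent on $D_K$.
\end{enumerate}

\smallskip\noindent\emph{The inverse on $R$-equivalence classes.}
Let $\iota:D\to Y$ be the inclusion. By~\eqref{eq:blowup} we have a map
$\rho=\varepsilon_*\sigma_*^{-1}:Y(K)/R\to D(K)/R$. It sends the class of
$\sigma(y')$ to that of $\varepsilon(y')$, and every point of $Y(K)$ has the
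form $\sigma(y')$. Thus (a) says that $\iota_*\rho$ is the identity, and (b)
says that $\rho\iota_*$ is the identity.

\smallskip\noindent\emph{The inverse on zero-cycles.}
Define $\rho:\CH_0(Y_K)\to\CH_0(D_K)$ by the same formula. A closed point $y$ of
$Y_K$ with residue field $K'$ gives a point of $Y(K')$, which we lift to
$y'\in Y'(K')$. Then $[y]$ and $\rho[y]$ are the pushforwards from $K'$ to $K$
of $[\sigma(y')]$ and $[\varepsilon(y')]$. Points that are $R$-equivalent are
rationally equivalent. Applying (a) and (b) over $K'$, we get
$\iota_*\rho[y]=[y]$, and also $\rho\iota_*[y]=[y]$ in $\CH_0(D_K)$ when
$y\in D_K$. The classes of closed points generate both groups.
\end{proof}

A smooth projective variety $W$ \emph{has a decomposition of the diagonal} if
$\deg:\CH_0(W_K)\to\mathbb Z$ is bijective for all $K\supset\CC$. It is
equivalent to ask that the generic point of $W$ be rationally equivalent over
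$\CC(W)$ to a point of $W(\CC)$ \cite[Lemma~1.3]{ACP}. Rational varieties have
this property. Theorem~\ref{thm:boundary} gives at once the following.

\begin{corollary}\label{cor:diagonal}
Let $D$ be a smooth connected ample divisor in a smooth projective variety $Y$.
If exactly one of $D$ and $Y$ has a decomposition of the diagonal, then
$Y\setminus D$ has only constant sprays.
\end{corollary}

For instance, a very general divisor $D$ of bidegree $(2,2)$ in
$\PP^2\times\PP^2$ has no decomposition of the diagonal; this is how its stable
irrationality is proved in \cite{BB}. Both $D$ and $\PP^2\times\PP^2$ are
algebraically elliptic, the former by \cite{Zai}, whereas
$(\PP^2\times\PP^2)\setminus D$ has only constant sprays.

\section{Complements of hypersurfaces in projective space}

\begin{theorem}[Theorem~\ref{main:complements}]\label{thm:complements}
\ComplementStatement
\end{theorem}

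The \emph{velocity} of a local spray $s$ at $x$ is $\partial_ts(x,0)\in T_xX$. A
smooth variety is algebraically elliptic if and only if the velocities of its
local sprays span every tangent space, see \cite{KZ} and
\cite[Lemma~2.5]{KZcubic}. We call this the local criterion.

\subsection{Quadrics with an isotropic vector}

\begin{notation}\label{not:quadric}
Let $V$ be a vector bundle on a smooth affine variety $B$, with a quadratic form
$q$ and polar form $\beta(x,y)=q(x+y)-q(x)-q(y)$. Suppose that $V$ has a section
$e$ such that $q(e)=0$ and $\beta(e,\cdot)$ is nonzero on every fiber. Since $B$
is affine, there is a section $f$ with $\beta(e,f)=1$. Replacing $f$ by
$f-q(f)e$, we arrange that $q(f)=0$. Let $V'$ be the orthogonal complement of
$e$ and $f$. Writing $(u,v,z)$ for $ue+vf+z$ with $z\in V'$, we have
\[
 q(u,v,z)=uv+q(z).
\]
A section $w$ of $V'$ defines the classical Eichler isometries
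\begin{align*}
 E_w(u,v,z)&=\bigl(u-\beta(z,w)-v\,q(w),\ v,\ z+vw\bigr),\\
 E'_w(u,v,z)&=\bigl(u,\ v-\beta(z,w)-u\,q(w),\ z+uw\bigr).
\end{align*}
Let $G$ be the group generated by all of them. We call a vector
$(u,v,z)\in V_b$ \emph{good} if $v\ne0$ and $\beta(z,\cdot)$ is nonzero on
$V'_b$.
\end{notation}

\begin{lemma}\label{lem:eichler}
In Notation~\ref{not:quadric}, let $b\in B$ be a point where $q$ has rank at
least three, and let $x\in V_b$ satisfy $q(x)\ne0$.
\begin{enumerate}
\item Some element of $G$ takes $x$ to a good vector.
\item If $x$ is good, the derivatives at $t=0$ of the curves $E_{tw}x$ and
$E'_{tw}x$ span the tangent space at $x$ of $\{q=q(x)\}\subset V_b$.
\item The variety $Z=\{q=1\}\subset V$ is irreducible. If $B$ is dominated by an
affine space, then so is $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every vector of $V'_b$ is the value of a section, and $q$ is nonzero on $V'_b$
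by the rank hypothesis. Write $x=(u,v,z)$. If $v=0$, then
$\beta(z,z)=2q(x)\ne0$, so a suitable $E'_w$ makes $v$ nonzero. Once $v\ne0$,
the maps $E_w$ preserve $v$ and give $z$ any value in $V'_b$. This proves~(1).

The derivatives in~(2) are $(-\beta(z,w),0,vw)$ and $(0,-\beta(z,w),uw)$. Those
of the first kind span a space of dimension $\dim V_b-2$ on which $dv$ vanishes.
Some derivative of the second kind has $dv\ne0$. Together they span a space of
dimension $\dim V_b-1$, as required.

The morphism $Z\to B$ is smooth and its general fiber is irreducible, so $Z$ is
irreducible. Write $V'$ as a quotient of $B\times\Aff^k$, and consider
\[
 B\times\Aff^k\times\Aff^k\longrightarrow Z,\qquad
 (b,w,w')\longmapsto E'_{w'}E_w(e+f).
\]
For general $(b,w)$ the vector $E_w(e+f)=(1-q(w),1,w)$ is good. By the
computation in~(2), the differential in $(w,w')$ at $(b,w,0)$ maps onto the
tangent space of the fiber $Z_b$. Hence the morphism is dominant, which
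proves~(3).
\end{proof}

\subsection{Polynomial parametrizations}
For a smooth hypersurface $\{F=0\}\subset\PP^n$ of degree $d$, put
$M_F=\{F=1\}\subset\Aff^{n+1}$. This variety is irreducible, being open in the
smooth hypersurface $\{F=w^d\}\subset\PP^{n+1}$. It maps onto
$\PP^n\setminus\{F=0\}$.

\begin{lemma}\label{lem:cubic}
If $D=\{F=0\}\subset\PP^4$ is a smooth cubic threefold, then $M_F$ is dominated
by an affine space.
\end{lemma}
\begin{proof}
Let $\Theta$ be the symmetric trilinear form with $F(x)=\Theta(x,x,x)$. Take a
line $\PP(\Lambda)\subset D$ through a general point of $D$. It is of the first
type in the sense of \cite[\S6]{CG}, which means that the map
\begin{equation}\label{eq:type}
 \operatorname{Sym}^2\Lambda\longrightarrow(\CC^5)^*,\qquad
 pp'\longmapsto\Theta(p,p',\cdot)
\end{equation}
is injective. The Gauss map of $D$ is finite, so the second fundamental form of
$D$ has rank three at a general point of this line.

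Let $B\simeq\SL_2$ be the variety of bases $b=(p,p')$ of $\Lambda$ with a fixed
determinant. It is dominated by an affine space. Put
\[
 V_b=\ker\Theta(p,p,\cdot),\qquad q_b(x)=3\Theta(p,x,x),\qquad e(b)=p'.
\]
Since $\Theta$ vanishes on $\Lambda^3$, the vector $e$ is an isotropic section
of $V$. By~\eqref{eq:type}, the form $\beta(e,\cdot)=6\Theta(p,p',\cdot)$ is
nonzero on each $V_b$. The form $q_b$ induces on $V_b/\CC p$ the second
fundamental form at $[p]$, so it has rank three for general $b$. By
Lemma~\ref{lem:eichler}(3), the variety $Z=\{q=1\}$ is dominated by an affine
space.

For $x\in V_b$ we have $F(x+tp)=F(x)+t\,q_b(x)$. This gives a morphism
\[
 \psi:Z\longrightarrow M_F,\qquad \psi(b,x)=x+(1-F(x))\,p.
\]
We check that it is dominant. The projection $V\to\CC^5$ is onto, because the
binary quadratic form $p\mapsto\Theta(p,p,x)$ always has a nontrivial zero. As
$q$ is not identically zero on $V$, a general $x\in\CC^5$ lies in some $V_b$
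with $q_b(x)\ne0$. This condition is unchanged by scaling $x$, so it holds for
general $x\in M_F$. Replacing $b$ by $(cp,c^{-1}p')$ for suitable $c$, we get
$q_b(x)=1$, and then $\psi(b,x)=x$.
\end{proof}

For higher degrees we use an affine variant of Morin's induction on residual
hypersurfaces \cite{Mor}. Set
\[
 m_1=2,\qquad m_d=m_{d-1}+\binom{m_{d-1}+d-2}{d-1}+1.
\]

\begin{lemma}\label{lem:morin}
Let $m\ge m_d$. Denote by $\mathcal F$ the space of forms of degree $d$ on
$\Aff^m$, and by $\mathcal P$ the space of polynomials of degree less than $d$.
There are an affine space $T$, a dominant morphism $T\to\mathcal F$,
$\tau\mapsto F_\tau$, and a morphism
$\Phi:T\times\mathcal P\times\Aff^k\to\Aff^m$ with the following property. For
every $(\tau,h)$, the image of $\Phi(\tau,h,\cdot)$ lies in $\{F_\tau+h=0\}$ and
has dimension at least $m-1$.
\end{lemma}
\begin{proof}
It suffices to construct $\Phi$ with $T$ replaced by an affine subspace
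$\mathcal N\subset\mathcal F$ such that $\SL_m\cdot\mathcal N$ is dense. Indeed,
$\SL_m$ is dominated by an affine space, through products of elementary
matrices, and for the form $F\circ g$ we can use
$g^{-1}\Phi(F,h\circ g^{-1},\cdot)$. For $d=1$ take $\mathcal N=\{x_1\}$ and
$\Phi(x_1,h,z)=(-h,z)$ with $z\in\Aff^{m-1}$.

Let $d\ge2$ and $r=m_{d-1}$. Use coordinates $(y,x)\in\Aff^r\times\Aff^{m-r}$.
Split $x$ into coordinates $x_I$, one for each monomial $y^I$ of degree $d-1$,
and a nonempty group $x'$ of further coordinates. Let $\mathcal N$ consist of
the forms congruent to $F_0=\sum x_Iy^I$ modulo the ideal $(x)^2$. The image of
the differential of $\GL_m\times\mathcal N\to\mathcal F$ at $(1,F_0)$ contains
all forms in $(x)^2$. It also contains
$\ell\,\partial F_0/\partial x_I=\ell y^I$ for every linear form $\ell$. So it
is all of $\mathcal F$, and $\GL_m\cdot\mathcal N$ is dense. Scaling a
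coordinate of $x'$ preserves $\mathcal N$, whence
$\SL_m\cdot\mathcal N=\GL_m\cdot\mathcal N$.

Let $F\in\mathcal N$ and $h\in\mathcal P$, and let $h_I\in\CC$ be the
coefficient of $y^I$ in $h$. As a polynomial in $y$, the sum $F+h$ has degree at
most $d-1$, and its part of degree $d-1$ is $\sum(x_I+h_I)y^I$. Take the data
$T',F',\Phi'$ given by induction for degree $d-1$ and $r$ variables. For
$\tau'\in T'$ and arbitrary $x'$, define the $x_I$ by
\[
 \sum(x_I+h_I)y^I=F'_{\tau'}(y).
\]
Then $(F+h)(\cdot,x)=F'_{\tau'}+h'$, where $h'$ has degree less than $d-1$ and
depends polynomially on $(F,h,\tau',x')$. Put
\[
 \Phi\bigl(F,h,(\tau',x',z)\bigr)=\bigl(\Phi'(\tau',h',z),\,x\bigr).
\]
This point lies on $\{F+h=0\}$. For fixed $(F,h)$ the values of $x$ are dense in
$\Aff^{m-r}$, and over each of them the image has dimension at least $r-1$.
Hence the image has dimension at least $m-1$.
\end{proof}

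\subsection{Absence of sprays}
We use the following theorems. A very general complex hypersurface of positive
dimension has no decomposition of the diagonal if its degree is at least five
\cite[Theorem~1.1]{Hot} or equal to four \cite[Theorem~1.1]{BBPZ}. A very
general cubic threefold has none either \cite{EGFS}.

\begin{proof}[Proof of Theorem~\ref{thm:complements}]
(1) For $d=1$ the complement is $\Aff^n$. For $d=2$ it is homogeneous under the
semisimple group $\operatorname{SO}_{n+1}$, whose Lie algebra is spanned by
nilpotent elements. The corresponding one-parameter subgroups satisfy the local
criterion. In the remaining cases of~(1), $\PP^n$ has a decomposition of the
diagonal and $D$ has none, so Corollary~\ref{cor:diagonal} applies.

(2) It is enough to dominate $M_F$. For $(d,n)=(3,4)$ this is
Lemma~\ref{lem:cubic}. For $n+1\ge m_d$, a general $F$ is of the form $F_\tau$,
and we apply Lemma~\ref{lem:morin} with $h=-1$.

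(3) The fourfold $M_F$ is the Milnor fiber of an isolated homogeneous
singularity, so it is homotopy equivalent to a bouquet of four-spheres
\cite{Mil}. It is dominated by an affine space by Lemma~\ref{lem:cubic}. It has
the smooth completion $Y=\{F=w^3\}\subset\PP^5$, with boundary $D$.

Let $K=\CC(D)$, and let $\zeta\in\CH_0(D_K)$ be the difference between the
generic point and a point of $D(\CC)$. Then $\zeta\ne0$. There is a dominant
rational map $\PP^3\dashrightarrow D$ of degree two \cite[Appendix~B]{CG}, so
$2\zeta=0$. The flat triple cover $Y\to\PP^4$ is totally ramified along $D$.
Hence $3\iota_*\zeta$ is the pullback of the difference of two $K$-points of
$\PP^4$, and it vanishes. Therefore $\iota_*\zeta=0$ in $\CH_0(Y_K)$. By
Theorem~\ref{thm:boundary}, $M_F$ has only constant sprays.

Finally, a smooth hyperplane section of $D$ is a rational surface. So the last
assertion follows from Corollary~\ref{cor:diagonal}, with $D$ as the ambient
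variety.
\end{proof}

\section{Complements of divisors of bidegree $(2,2)$ in $\PP^2\times\PP^3$}

\begin{theorem}[Theorem~\ref{main:family}]\label{thm:family}
\FamilyStatement
\end{theorem}

We take for $\Omega$ the set of smooth divisors $D$ such that every fiber of
$D\to\PP^2$ is a quadric of rank at least three. Symmetric $4\times4$ matrices
of rank at most two have codimension three, and the fiber over a given point of
$\PP^2$ can be prescribed. Hence $\Omega$ is open and dense.

\subsection{Quadric bundles with a section}

\begin{proposition}\label{prop:section}
Let $B$ be an algebraically elliptic variety, and let $Q\subset\PP(V)$ be a
family of quadrics of rank at least three, defined by a quadratic form on a
vector bundle $V\to B$ with values in a line bundle. Suppose that $Q\to B$ has a
section meeting each fiber at a smooth point. Then $X=\PP(V)\setminus Q$ is
algebraically elliptic.
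\end{proposition}
\begin{proof}
Let $p:X\to B$ be the projection. Fix $x\in X$ and put $b=p(x)$. Two line
bundles on $B$ are involved: the one in which the form takes values, and the
subbundle of $V$ given by the section. On a smooth affine base where both are
trivial, we are in the situation of Notation~\ref{not:quadric}.

\smallskip\noindent\emph{Velocities along the fiber.}
Choose such an affine neighborhood $B_0$ of $b$. The group $G$ acts on
$p^{-1}(B_0)$. By Lemma~\ref{lem:eichler}(1), some $g\in G$ takes a
representative of $x$ to a good vector. A nonzero level set of $q$ in $V_b$ is
an \'etale cover of $p^{-1}(b)$. So, by Lemma~\ref{lem:eichler}(2), the
velocities at $x$ of the local sprays $g^{-1}E_{tw}g$ and $g^{-1}E'_{tw}g$ span
$\ker dp_x$.

\smallskip\noindent\emph{Lifting a spray from the base.}
Let $s_B:B_0\times\Aff^1\to B$ be a local spray, with $B_0$ an affine
neighborhood of $b$. Pull $V$, the form and the section back by $s_B$. Since
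$\operatorname{Pic}(B_0\times\Aff^1)=\operatorname{Pic}(B_0)$, we may shrink
$B_0$ and use Notation~\ref{not:quadric} over $B_0\times\Aff^1$. We regard $x$ as
a point over $(b,0)$. By Lemma~\ref{lem:eichler}(1), after replacing $e,f$ by
their images under an element of $G$, we have $v\ne0$ at $x$.

Choose an affine neighborhood $U\subset p^{-1}(B_0)$ of $x$ on which $v\ne0$. A
point $y\in U$ has a unique representative $(u(y),1,z(y))$ over $(p(y),0)$. The
value $c(y)$ of $q$ on this vector is a unit on $U$. As $U\times\Aff^1$ is
affine, $z$ extends from $U\times\{0\}$ to a section $\widetilde z(y,t)$ of the
pullback of $V'$ to $U\times\Aff^1$. The vector
\[
 \bigl(c(y)-q(\widetilde z(y,t)),\ 1,\ \widetilde z(y,t)\bigr)
\]
lies in the fiber of $V$ over $s_B(p(y),t)$, and $q$ takes on it the nonzero
value $c(y)$. It therefore defines a point $s(y,t)\in X$, and $s(y,0)=y$. The
velocity of $s$ at $x$ projects to the velocity of $s_B$ at $b$.

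The velocities of the sprays $s_B$ span $T_bB$. Together with the first step,
this verifies the local criterion at $x$.
\end{proof}

\subsection{Moving the indeterminacy of a section}
The next lemma is a case of the standard relation between quadric surface
bundles and quaternion algebras, compare \cite{APS}. We include a direct proof.

\begin{lemma}\label{lem:local-section}
Let $D\in\Omega$, and suppose that $D\to\PP^2$ has a rational section. Then for
every $b\in\PP^2$ it has a rational section which is regular at $b$.
\end{lemma}
\begin{proof}
Let $A$ be the local ring of $\PP^2$ at $b$, with maximal ideal $\mathfrak m$
and fraction field $K$. We need an isotropic vector over $A$ which is nonzero
modulo $\mathfrak m$. Diagonalize the equation of $D$ over $A$ as
$\langle a_1,a_2,a_3,a_4\rangle$, with $a_1,a_2,a_3$ units. We have
$a_4\notin\mathfrak m^2$, since otherwise $D$ would be singular at the vertex of
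the fiber over $b$. After multiplying by $-a_1a_2a_3$ and rescaling the
coordinates by units, the form becomes
\[
 z^2-\delta w^2,\qquad \delta\notin\mathfrak m^2.
\]
Here $w\in A$, and $z$ runs over the pure quaternions of the Azumaya algebra
$H=(-a_2a_3,-a_1a_3)_A$.

The Brauer group of a regular domain injects into that of its fraction field
\cite[Theorem~7.2]{AG}. So an Azumaya algebra over a regular semilocal domain is
a matrix algebra as soon as it is generically split. If $H_K$ is split, then
$H\simeq M_2(A)$, and we take for $z$ a nilpotent matrix unit, with $w=0$.

Suppose that $H_K$ is a division algebra. An isotropic vector over $K$ then has
$w\ne0$, so $\delta$ is the square of a pure quaternion of $H_K$. Consequently
$\delta$ is not a square in $K$, and $K(\sqrt\delta)$ splits $H_K$. The ring
$S=A[\sqrt\delta]$ is a regular semilocal domain, because $\delta$ is a unit or
a regular parameter. Hence $H\otimes_AS\simeq M_2(S)$.

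This makes $S^2$ a left $H$-module, free of rank four over $A$. Modulo
$\mathfrak m$ it is a four-dimensional module over $M_2(\CC)$, hence free of
rank one. By Nakayama's lemma and comparison of ranks, $S^2\simeq H$ as a left
$H$-module. Multiplication by $\sqrt\delta$ is an endomorphism of this module,
so it is right multiplication by some $z\in H$ with $z^2=\delta$. Since $\delta$
is not a square in $K$, the quaternion $z$ is pure. Thus $(z,1)$ is the required
vector.
\end{proof}

We shall use two facts established in the proof of \cite[Theorem~1]{HPT}. First,
a very general divisor $D$ of bidegree $(2,2)$ in $\PP^2\times\PP^3$ has no
decomposition of the diagonal \cite[\S\S2, 4, 5]{HPT}. Second, the smooth
divisors for which $D\to\PP^2$ has a multisection of odd degree, and hence a
rational section by Springer's theorem, are dense in the Euclidean topology
\cite[\S\S3, 6]{HPT}.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
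(1) Let $D\in\Omega$. The vertices of the singular fibers of $D\to\PP^2$ sweep
out at most a curve in $\PP^3$, and the lines lying on fibers form a family of
dimension three. A general line $\ell\subset\PP^3$ therefore misses the vertices
and lies on no fiber. Thus $T=D\cap(\PP^2\times\ell)$ is a finite double cover
of $\PP^2$. It is smooth by Bertini's theorem, and connected because it is ample
in $\PP^2\times\ell$. Being fibered in conics over $\ell$, it is a rational
surface. So it is covered by affine planes and is algebraically elliptic.

The pullback of $D\to\PP^2$ to $T$ has a tautological section, which avoids the
vertices. By Proposition~\ref{prop:section}, the fivefold $X_D\times_{\PP^2}T$
is algebraically elliptic. It is an image of $\Aff^6$ by \cite{Kus}, and it maps
onto $X_D$.

(2) It suffices to prove that $X_D$ is elliptic whenever $D\in\Omega$ has a
rational section over $\PP^2$. Fix $b\in\PP^2$. Lemma~\ref{lem:local-section}
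gives a rational section which is regular at $b$. Its domain is
$B=\PP^2\setminus\Sigma$ with $\Sigma$ finite. Along a section the projection
$D\to\PP^2$ is a submersion, so the section meets each fiber at a smooth point.

The surface $B$ is algebraically elliptic. Indeed, take an affine plane through
a given point of $B$. Translation in a general direction, restricted to the
lines that miss $\Sigma$, is a local spray near that point, and two such
directions span the tangent plane. By Proposition~\ref{prop:section}, the part
of $X_D$ over $B$ is elliptic. Since $b$ was arbitrary, $X_D$ satisfies the
local criterion everywhere.

(3) This follows from Corollary~\ref{cor:diagonal} and the first fact quoted
above.
\end{proof}

\medskip

\par\noindent\textit{Remark.}
Theorem~\ref{main:boundary} relates the remaining cubic cases to the rationality
problem. For $n\ge5$, a nonconstant spray on the complement of a very general
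cubic in $\PP^n$ would give that cubic a decomposition of the diagonal. For a
smooth cubic surface $\{F=0\}\subset\PP^3$, a local spray on the complement
lifts to the \'etale cover $M_F$, because $\Aff^1$ is simply connected. A
nonconstant one would therefore force the cubic threefold $\{F=w^3\}$ to have a
single $R$-equivalence class over every field containing $\CC$.

\end{document}
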